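\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\Wh}{Wh}
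\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title[Functorial lifts of generic cusp forms to $F_4$]{On functorial lifts of generic cusp forms to $F_4$: the case of $\mathrm{PGSp}_8$ and $\mathrm{PGSO}_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Langlands functoriality for $\Spin_8(\C)\subset\Spin_9(\C)\subset F_4(\C)$ predicts lifts from $\PGSO_8$ and $\PGSp_8$ to the split exceptional group $F_4$. We prove that every globally generic cuspidal representation of $\PGSp_8$ over a number field has a weak lift to $F_4$. Moreover, the lift can be taken cuspidal and globally generic whenever the spin $L$-function has no pole at $s=1$. We also construct cuspidal and globally generic lifts from $\PGSO_8$. No local hypothesis is imposed. The cusp forms are obtained from a Fourier coefficient of a residual representation of $E_8$.
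\end{abstract}

\maketitle

\section{Introduction}

Functorial lifts of globally generic cusp forms are well understood for classical groups. Cogdell, Kim, Piatetski-Shapiro and Shahidi \cite{CKPSS} lifted such forms to general linear groups, and the automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS2} goes in the opposite direction. Together they give endoscopic lifts between classical groups with cuspidal and globally generic image. For exceptional groups much less is known. Hundley and Liu \cite{HL} constructed a descent from $\mathrm{GL}_7$ to $G_2$ under a local assumption.

Here we take the target to be the split group $F_4$. Let $F$ be a number field with adele ring $\A$, and write $c(\pi_v)$ for the Satake parameter of an unramified representation. Given a homomorphism of dual groups, we call $\sigma$ a \emph{weak lift} of $\pi$ if $c(\sigma_v)$ is the image of $c(\pi_v)$ for almost all $v$. The inclusions
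\[
\Spin_8(\C)\subset \Spin_9(\C)\subset F_4(\C)
\]
exhibit $\PGSp_8$ as an elliptic endoscopic group of $F_4$, and the split group $\PGSO_8$ as one of $\PGSp_8$. The Lie algebra of $F_4$ is the sum of $\so_9$ and its spin representation. So the parameter of a generic cusp form on $\PGSp_8$ should remain elliptic in $F_4(\C)$ exactly when its spin $L$-function is holomorphic at $s=1$. Functoriality and the global generic packet conjecture (see \cite{Sh2}) then predict the following.

\begin{conjecture}\label{conj}
Let $\pi$ be an irreducible globally generic cuspidal automorphic representation of $\PGSp_8(\A)$. Then $\pi$ has a weak lift to an irreducible automorphic representation $\sigma$ of $F_4(\A)$. If $L^S(s,\pi,\mathrm{spin})$ is holomorphic at $s=1$, then $\sigma$ can be chosen cuspidal and globally generic.
\end{conjecture}

\begin{theorem}\label{main}
Conjecture \ref{conj} holds over every number field.
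\end{theorem}

We deduce this from a theorem on split even orthogonal groups. Let $r_1=\std$, $r_2$ and $r_3$ be the three eight-dimensional irreducible representations of $\Spin_8(\C)$.

\begin{theorem}\label{orth}
Let $\tau$ be an irreducible globally generic cuspidal automorphic representation of $\PGSO_{2k}(\A)$. Let $S$ consist of the archimedean places and the places where $\tau$ is ramified. Assume one of the following.
\begin{enumerate}
\item $k=4$, and $L^S(s,\tau,r_i)$ is holomorphic at $s=1$ for $i=1,2,3$.
\item $k=5$, and $L^S(s,\tau,\std)$ has a pole at $s=1$.
\end{enumerate}
For $v\notin S$, the class $c(\tau_v)$ determines a unique semisimple class of $\Spin_9(\C)$: by inclusion if $k=4$, and by intersection if $k=5$. There is an irreducible globally generic cuspidal automorphic representation $\sigma$ of $F_4(\A)$ such that, for every $v\notin S$, the representation $\sigma_v$ is unramified and $c(\sigma_v)$ is the image of this class.
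\end{theorem}

\begin{remark}
By Lemma \ref{rankone} below, the partial $L$-function of degree $26$ of $\sigma$ has a double pole at $s=1$ in case (1), and a simple pole in case (2). At the places in $S$ we assert only that $\sigma_v$ is generic.
\end{remark}

\begin{remark}
The stable trace formula yields weak endoscopic transfers in various situations; see \cite{TT} for a recent example. Such arguments do not detect Whittaker coefficients. To our knowledge, cuspidal and globally generic lifts from $\PGSp_8$ or $\PGSO_8$ to $F_4$ have not been constructed before. Our proof does not use the trace formula.
\end{remark}

We follow the descent method of \cite{GRS2}. From $\tau$ we build a residual representation of $E_8$, and we take its Fourier coefficient along the nilpotent orbit $D_4$, whose reductive centralizer is $F_4$. Integrals of this kind on exceptional groups are studied in \cite{GH,Gi,HL}. We recall also that Ginzburg and Hundley considered a descent to $F_4$, starting from $E_6$, in unpublished work which we have not seen. We do not claim the idea of using $E_8$ for a descent to $F_4$.

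Two steps differ from the classical case. First, the double coset computation at unramified places is replaced by the fact that a certain affine subspace of the Lie algebra meets a nilpotent orbit closure in one point. This is related to the study of slices and nilpotent cones in \cite{FJLS}. Second, we do not show that all the descended functions are cuspidal. We cut out a subspace by a condition at one finite place, and prove that it is cuspidal and generic. Our root exchanges are organized by the deformation argument of Gomez, Gourevitch and Sahi \cite{GGS}.

Section 2 fixes notation, and Section 3 constructs the residual representation. Section 4 contains the geometric statement, which Section 5 applies at the unramified places. Non-vanishing and cuspidality are proved in Sections 6 and 7, and the two theorems in Section 8.

\section{Notation and preliminaries}

\subsection{Root systems and groups}
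\begin{itemize}
\item $\Lambda=\{x\in\Z^4:\sum x_i\in2\Z\}$ and $\Lambda^*=\Z^4\cup(\Z+\frac12)^4$. The standard basis is $\varepsilon_1,\dots,\varepsilon_4$, and $x\cdot y$ is the Euclidean product.

\item $\Phi_l$ and $\Phi_s$ are the sets of $x\in\Lambda^*$ with $x\cdot x=2$ and $x\cdot x=1$. Their union is a root system of type $F_4$, which we order by $\mu=(8,3,2,1)$. The half sums of the positive long and short roots are $\rho=(3,2,1,0)$ and $\rho_s=\frac12(5,1,1,1)$.

\item $\Phi_s$ consists of three classes modulo $\Lambda$. Each class can be written $\{\pm u_1,\dots,\pm u_4\}$ with
\begin{equation}\label{uj}
u_j\cdot\rho=j-1,\qquad 0<u_1\cdot\mu<\dots<u_4\cdot\mu .
\end{equation}
The values $u_j\cdot\mu$ in the three classes are $(1,2,3,8)$, $(2,3,4,7)$ and $(1,4,5,6)$.

\item $G$ is the split group of type $E_8$ over $F$, with split maximal torus $T$, Weyl group $W$, Lie algebra $\g$ and Killing form $\langle\,,\rangle$. We identify both $X^*(T)$ and $X_*(T)$ with $\{(x,y)\in\Lambda^*\times\Lambda^*:x-y\in\Lambda\}$. The roots are $(\alpha,0)$ and $(0,\alpha)$ with $\alpha\in\Phi_l$, and $(u',u)$ with $u,u'\in\Phi_s$ in the same class. Cocharacters are identified with their differentials.

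\item $S_m$ is the irreducible representation of $\mathrm{SL}_2$ of dimension $m$.

\item $(e,h,f)$ is a principal triple in the algebra $\so_8$ with roots $(\alpha,0)$. Here $h=(2\rho,0)$, and $f$ is a sum of root vectors for the negative simple roots.

\item $P=MU$ is the parabolic subgroup with $M=Z_G(h)$ and with positive $h$-weights on $\fu$. The group $M$ has type $E_6$, and $\dim U=84$. The opposite parabolic is $\overline P=M\overline U$.

\item $H$ is the connected centralizer of $(e,h,f)$. Each $r_i$ restricts to $S_7\oplus S_1$. Hence $H$ is split of type $F_4$, with roots $\Phi_l\cup\Phi_s$ and with a maximal torus $T_H$ such that $X_*(T_H)=0\times\Lambda$ and $X^*(T_H)=\Lambda^*$. Under $\mathrm{SL}_2\times H$,
\begin{equation}\label{dec}
\g=\fh\oplus S_3\oplus S_{11}\oplus(S_7\otimes J),
\end{equation}
where $J$ is irreducible of dimension $26$, with non-zero weights $\Phi_s$. We write $v_6,v_4,\dots,v_{-6}$ for a weight basis of $S_7$ with $fv_i=v_{i-2}$.

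\item $(e',h',f')$ is a principal triple of $\fh$ with $h'=(0,2\mu)$. Under it $J=S_{17}\oplus S_9$. The maximal unipotent subgroup of $H$ for the positive roots is $N$, and $B^-$ is the opposite Borel subgroup. We put $V=NU$, so that $\dim V=108$.

\item $Q$ is the parabolic subgroup of $G$ whose roots $\gamma$ satisfy $\gamma\cdot(\mu,\mu)\le0$. Its Levi subgroup $L_Q$ has the roots $(u,-u)$, $u\in\Phi_s$, and is of type $D_4$. The nilradical of $\fq$ is $\fq^\perp$.

\item $\cO$ is the nilpotent orbit $E_6$ of $\g$. It has dimension $216$, and its reductive centralizer has type $G_2$. Its weighted Dynkin diagram is $0$ on the unique subdiagram $D_4$ and $2$ elsewhere \cite[\S13.1]{Ca}. So $Q$ is conjugate to its Jacobson--Morozov parabolic. Therefore $\overline\cO=\Ad(G)\fq^\perp$, and each element of $\cO$ lies in the nilradical of exactly one conjugate of $\fq$.
\end{itemize}

\subsection{Unramified representations}\label{unr}
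We regard $G(\C)$ as the dual group of $G$. Fix $w_1\in W$ carrying $\Phi_l\times0$ to the roots of $L_Q$. It maps $0\times\Lambda$ onto $X^*(L_Q)=\{(x,x):x\in\Lambda^*\}$. Write $w_1(0,a)=(\iota a,\iota a)$. The isomorphism $\iota:\Lambda\to\Lambda^*$ halves squared lengths, so it maps the coroots of $H$ onto its roots. We use $\iota$ to identify $H(\C)$ with the dual group of $H$. Then $T_H(\C)$ is a common maximal torus of $\Spin_8(\C)$, $\Spin_9(\C)$ and $F_4(\C)$.

Let $v$ be a finite place, with uniformizer $\varpi$ and residue field of order $q$. For $t\in T_H(\C)$, the element $w_1t\in X^*(L_Q)\otimes\C^\times$ defines an unramified character $\chi_t$ of $L_Q(F_v)$. With normalized induction, put
\[
I_G(t)=\Ind_{Q(F_v)}^{G(F_v)}\chi_t,\qquad I_H(t)=\Ind_{B^-(F_v)}^{H(F_v)}\chi_t|_{T_H(F_v)} .
\]
Their unramified constituents have Satake parameters $h(q^{1/2})t$ and $t$.

We call $t$ \emph{small} if $|\alpha(t)|<q$ for all roots $\alpha$ of $H$. Equivalently, $|\chi_t(\alpha^\vee(\varpi))|<q$ for all coroots. In that case $I_H(t)$ is irreducible by Kato's criterion \cite{Ka}, since the dual group is simply connected.

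\subsection{Fourier coefficients}
Fix a non-trivial character $\psi$ of $F\backslash\A$, and write $[C]=C(F)\backslash C(\A)$. Let $C\subset G$ be a unipotent $F$-subgroup with Lie algebra $\mathfrak c$, and let $X\in\g(F)$ be orthogonal to $[\mathfrak c,\mathfrak c]$. For a smooth function $\varphi$ on $[G]$ we put
\[
\psi_X(\exp x)=\psi(\langle X,x\rangle),\qquad \cF_{\mathfrak c,X}(\varphi)=\int_{[C]}\varphi(c)\psi_X(c)^{-1}\,dc .
\]
We write $g\varphi$ for the right translate. The \emph{descent} of $\varphi$ is the function
\[
\Phi_\varphi(g)=\cF_{\fu,f}(g\varphi),\qquad g\in[H].
\]
Its Whittaker coefficient with respect to $(N,\psi_{f'})$ is $\cF_{\fv,f+f'}(\varphi)$.

We use root exchange \cite[Chapter 7]{GRS2}, \cite{GGS} in the following form. Let $d$ and $Z$ be commuting $F$-cocharacters, where $d$ has even weights on $\g$. For a real parameter $\lambda$ put $d_\lambda=d+\lambda Z$. Let $\g_\lambda^{>1}$ be the sum of the weight spaces of $d_\lambda$ of weight $>1$, and let $E_\lambda$ be the space of weight $1$. Then $E_\lambda=0$ for all but finitely many $\lambda$, and $E_\lambda=E_\lambda^-\oplus E_\lambda^+$ according to the sign of the $Z$-weight.

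Let $\fn_0$ be an $F$-subalgebra stable under $d$ and $Z$, with positive $d_\lambda$-weights, and put $\fv_\lambda=\fn_0+\g_\lambda^{>1}$ and $V_\lambda=\exp\fv_\lambda$. If $\lambda-$ and $\lambda+$ denote numbers slightly smaller and larger than $\lambda$, then $\fv_{\lambda\pm}=\fv_\lambda+E^\pm_\lambda$. Suppose that $X\in\g(F)$ satisfies:
\begin{itemize}
\item[(E1)] $X$ is orthogonal to $[\fv_\lambda+E_\lambda,\fv_\lambda]$;
\item[(E2)] the form $\omega(x,y)=\langle X,[x,y]\rangle$ on $E_\lambda$ is $Z$-invariant, and its radical is contained in $E^+_\lambda$.
\end{itemize}
Let $Y_\lambda$ be a complement to $\fn_0\cap E_\lambda$ in this radical, and write $\cF_\lambda=\cF_{\fv_\lambda,X}$. We let elements of $E_\lambda$ act through the exponential map.

\begin{lemma}\label{exch}
Let $R$ be a $G(\A)$-stable space of smooth functions on $[G]$.
\begin{enumerate}
\item If $\cF_{\lambda-}$ vanishes on $R$, then so does $\cF_{\lambda+}$.
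\item If $X$ is orthogonal to $E_\lambda$, then for $\varphi\in R$ we have, with absolute convergence,
\[
\int_{[Y_\lambda]}\cF_{\lambda-}(y\varphi)\,dy=\int_{E_\lambda^-(\A)}\cF_{\lambda+}(x\varphi)\,dx .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[E_\lambda,E_\lambda]\subset\fv_\lambda$, the spaces $E_\lambda^\pm$ are isotropic, and $\omega$ puts $E^-_\lambda$ and $E_\lambda^+/\mathrm{rad}\,\omega$ in duality. So the characters of $[V_{\lambda-}]$ which extend $\psi_X|_{V_\lambda}$ are the conjugates of $\psi_X$ under $E_\lambda^+(F)$. Fourier expansion gives $\cF_\lambda(\varphi)=\sum_\gamma\cF_{\lambda-}(\gamma\varphi)$, with $\gamma$ running over $(E_\lambda^+/\mathrm{rad}\,\omega)(F)$. Since $\cF_{\lambda+}$ is an integral of translates of $\cF_\lambda$, we get (1). In the situation of (2), the same argument gives
\[
\int_{[Y_\lambda]}\cF_\lambda(y\varphi)\,dy=\sum_{\gamma\in E_\lambda^-(F)}\cF_{\lambda+}(\gamma\varphi).
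\]
This is the Fourier series of a smooth function. We replace $\varphi$ by $x\varphi$ and integrate over $x\in[E^-_\lambda]$.
\end{proof}

\subsection{Results on orthogonal groups}\label{ck}
Let $\tau$ be a globally generic cuspidal representation of $\PGSO_{2k}(\A)$. Its pullback to $\mathrm{SO}_{2k}(\A)$ has a globally generic cuspidal constituent. By \cite[\S\S7, 10]{CKPSS} the following hold.
\begin{itemize}
\item[(A1)] There is an isobaric sum of distinct unitary cuspidal representations on $\mathrm{GL}_{2k}(\A)$ with Satake parameters $\std(c(\tau_v))$, $v\notin S$. Thus $L^S(s,\tau,\std)$ is finite and non-zero for real $s\ge1$, except for a simple pole at $s=1$ when the trivial character is a summand.
\item[(A2)] Each $\tau_v$ is a quotient of a standard module whose exponents, in the coordinates of the standard representation, have absolute value $<\frac12$.
\end{itemize}
The analogue of (A1) holds for $\PGSp_8$. For $k=4$ we may twist by triality, so both statements apply to each $r_i$.

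\section{A residual representation}

From now until Section \ref{last}, $\tau$ and $S$ are as in Theorem \ref{orth}. Let $L\subset M$ be the Levi subgroup containing $T$ with the roots $(0,\alpha)$ if $k=4$, and with the additional roots $(\pm\varepsilon_4,\pm\varepsilon_i)$ if $k=5$. Its center is a split torus, and $L/Z_L\simeq\PGSO_{2k}$. We view $\tau$ as a representation of $L(\A)$.

Let $v\notin S$. The class $c(\tau_v)$ has a representative $t_v\in T_H(\C)$. This is clear for $k=4$. For $k=5$ it holds because $\std(c(\tau_v))$ has the eigenvalue $1$ by (A1). The class of $t_v$ in $\Spin_9(\C)$ is then unique, since the representation ring of $\Spin_{10}$ maps onto that of $\Spin_9$. By (A2) we have $q^{-1/2}<|\varepsilon_i(t_v)|<q^{1/2}$ for all $i$. Hence $t_v$ is small.

Put $\mathfrak a=X_*(Z_L)\otimes\mathbb R$. This is $\mathbb R^4\times0$ for $k=4$, and its subspace $x_4=0$ for $k=5$. It contains $s_0=h/2=(\rho,0)$. Each root $\beta$ of $Z_L$ gives a representation $r_\beta$ of $\Spin_{2k}(\C)$ on the corresponding root space of the dual group. The list is
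\[
\begin{array}{lll}
k=4:&\beta\in\Phi_l,\ \ \Phi_s, &\dim r_\beta=1,\ 8;\\[2pt]
k=5:&\beta=\pm\varepsilon_i\pm\varepsilon_j,\ \ \pm\varepsilon_i,\ \ \tfrac12(\pm1,\pm1,\pm1,0)\quad(i,j\le3),&\dim r_\beta=1,\ 10,\ 16 .
\end{array}
\]
Let $M_\beta(z)$ be the global intertwining operator of rank one for $\tau$ and $\beta$, in the variable $z=\beta\cdot s$, $s\in\mathfrak a_\C$.

\begin{lemma}\label{rankone}
Let $j\ge1$ be an integer. If $j=1$ and $\dim r_\beta\in\{1,10\}$, then $L^S(z,\tau,r_\beta)$ has a simple pole at $z=j$, and $M_\beta(z)$ has at most a simple pole there. Otherwise both are holomorphic at $z=j$, and $L^S(j,\tau,r_\beta)\ne0$.
\end{lemma}

\begin{proof}
On vectors unramified outside $S'\supset S$, the operator $M_\beta(z)$ is the product of $L^{S'}(z,\tau,r_\beta)/L^{S'}(z+1,\tau,r_\beta)$ and the local operators at $S'$. If $\dim r_\beta=1$, the $L$-function is the zeta function. If $\dim r_\beta\le10$, the local integrals converge for $\mathrm{Re}\,z>\frac12$ by (A2). In these cases the lemma follows from (A1) and our hypothesis.

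If $\dim r_\beta=16$, we are dealing with the maximal parabolic of type $D_5$ in $E_6$, which is not self-associate. Hence $M_\beta(z)$ and the Eisenstein series are holomorphic for $\mathrm{Re}\,z\ge0$ \cite[IV.3.12]{MW}. The local operators never vanish identically, so the quotient of $L$-functions is holomorphic there. Moving left from the region of convergence, we see that $L^S(z,\tau,r_\beta)$ is holomorphic there too. The Whittaker coefficient of the Eisenstein series is $L^S(1+z,\tau,r_\beta)^{-1}$ times local Jacquet integrals, which can be made non-zero \cite[Chapter 7]{Sh1}. This gives the non-vanishing.
\end{proof}

For $Z\in X_*(T)$, let $P_Z$ be the parabolic subgroup of $G$ with non-negative $Z$-weights, and put $n(Z)=\max_{w\in W}\,ws_0\cdot Z$.

\begin{proposition}\label{res}
There is an irreducible subrepresentation of $L^2([G])$ whose space $R$ of smooth vectors has the following properties.
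\begin{enumerate}
\item For $v\notin S$, the component $R_v$ is the unramified constituent of $I_G(t_v)$.
\item For $\varphi\in R$, $Z\in X_*(T)$ and $a\in\A^\times$, the constant term along $P_Z$ satisfies
\[
\varphi_{P_Z}(Z(a)g)=\delta_{P_Z}(Z(a))^{1/2}|a|^{-n(Z)}\varphi_{P_Z}(g).
\]
\item For some $\varphi\in R$, the constant term $\varphi_{\overline P}$ has a non-zero Whittaker coefficient on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a parabolic subgroup $P_L\subset P$ with Levi subgroup $L$, and let $E(\xi,s)$ be the Eisenstein series induced from $\tau$ along $P_L$. We allow smooth sections $\xi$; see \cite{Lap}. Let $\Pi$ be the set of $\beta$ with $\beta\cdot s_0=1$ and $\dim r_\beta\in\{1,10\}$. Thus
\[
\Pi=\{\varepsilon_1-\varepsilon_2,\ \varepsilon_2-\varepsilon_3,\ \varepsilon_3\pm\varepsilon_4\}\quad(k=4),\qquad
\Pi=\{\varepsilon_1-\varepsilon_2,\ \varepsilon_2-\varepsilon_3,\ \varepsilon_3\}\quad(k=5).
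\]
From the list of roots, every $\beta$ with $\beta\cdot s_0>0$ is a non-negative real combination of $\Pi$. Put $p(s)=\prod_{\beta\in\Pi}(\beta\cdot s-1)$.

Up to conjugation, the terms in the cuspidal components of $E(\xi,s)$ are the functions $M_{P'|P_L}(s)\xi$, where $P'$ runs over the parabolic subgroups with Levi subgroup $L$. Such a term has exponent $s$ along $P'$. The operator $M_{P'|P_L}(s)$ is a product of the $M_\beta$ for the $\beta$ which are positive for $P_L$ and negative for $P'$. For these $\beta$ the number $\beta\cdot s_0$ is a non-negative integer, and $M_\beta$ is holomorphic at $0$. By Lemma \ref{rankone}, $p(s)M_{P'|P_L}(s)$ is holomorphic at $s_0$. It vanishes there unless all $\beta\in\Pi$ are negative for $P'$, in which case $P'\subset\overline P$. By \cite[IV.1.9]{MW},
\[
\varphi=p(s)E(\xi,s)\big|_{s=s_0}
\]
is defined. Its cuspidal exponents are antidominant $W$-conjugates of $s_0$, with no polynomial factors. So $\varphi$ is square-integrable \cite[I.4.11]{MW}. It also satisfies (2). Indeed, $-1\in W$ and $\tau$ is trivial on $Z_L(\A)$, so the two sides of (2) have the same cuspidal components.

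The constant term of $E(\xi,s)$ along $\overline P$ is a sum of Eisenstein series on $M$, indexed by certain $w\in W_M\backslash W/W_L$. The center of $M$ acts on the term $w$ through the projection of $ws$. The projection of $ws_0$ equals $s_0$ only if $ws_0=s_0$, that is, only if $w\in W_M$. Since $s_0$ is the only exponent of $\varphi_{\overline P}$, we obtain
\[
\varphi_{\overline P}=E^M\big(p(s)M_{P'|P_L}(s)\xi,s\big)\big|_{s=s_0},\qquad P'=(P_L\cap M)\overline U .
\]
Here $E^M$ is holomorphic at $s_0$, because $s_0$ is orthogonal to the roots of $M$.

Take $\xi$ factorizable and unramified outside $S$. By the formulas of Gindikin--Karpelevich and Casselman--Shalika, the Whittaker coefficient of $\varphi_{\overline P}$ at a suitable torus element is a non-zero multiple of the value at $s_0$ of
\[
p(s)\prod_{\beta\cdot s_0>0}\frac{L^S(\beta\cdot s,\tau,r_\beta)}{L^S(1+\beta\cdot s,\tau,r_\beta)}
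\prod_{\beta>0,\ \beta\cdot s_0=0}\frac1{L^S(1+\beta\cdot s,\tau,r_\beta)}\ \prod_{v\in S}W_v\big(M_{P'|P_L,v}(s)\xi_v\big).
\]
Here $W_v$ is the Jacquet integral on $M(F_v)$. By Lemma \ref{rankone}, the expression before the last product is finite and non-zero at $s_0$. For $v\in S$, take $\xi_v$ supported in $P\overline U$, of the form $\xi_v(m\bar u)=\xi^M_v(m)\phi_v(\bar u)$ with $\phi_v\in C_c^\infty(\overline U(F_v))$ of integral $1$. The intertwining integral then restricts to $\xi_v^M$ on $M(F_v)$, and we choose $\xi_v^M$ with $W_v(\xi_v^M)\ne0$ at $s_0$. So (3) holds for this $\varphi$, and by continuity for some $K$-finite $\xi$ unramified outside $S$.

The corresponding $\varphi$ generates a finite direct sum of irreducible representations. We take a summand on which (3) holds. At $v\notin S$ it is unramified with Satake parameter $h(q^{1/2})t_v$, which gives (1).
\end{proof}

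\section{A transversal slice}

\begin{lemma}\label{Q}
We have $Q\cap H=B^-$ and $Q\cap HU=B^-(Q\cap U)$, and $f$ is orthogonal to $\fq\cap\fu$. On $T_H(F_v)$,
\begin{equation}\label{mod}
\delta_Q^{1/2}\,\big|\det\Ad|_{\fu/\fu\cap\fq}\big|=\delta_{B^-}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The roots $(\alpha,0)$ with $\alpha>0$ are not roots of $Q$, so $f\perp\fq\cap\fu$. A long root $(0,\alpha)$ of $H$ is a root of $Q$ exactly when $\alpha<0$.

Let $u$ be a short root, in the class $\{\pm u_j\}$. The root spaces $(u',u)$ span an orthogonal representation of $\so_8$ of dimension $8$, and the root vector of $H$ for $u$ is its $\mathrm{SL}_2$-invariant vector. This vector is anisotropic and has $h$-weight zero. So it has non-zero components exactly at $(u_1,u)$ and $(-u_1,u)$. By \eqref{uj} it lies in $\fq$ if and only if $u<0$. Hence $Q\cap H=B^-$. The cocharacter $h$ lies in $Q$, centralizes $H$ and contracts $U$, which gives the second equality.

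For \eqref{mod} we count the roots with a given restriction to $T_H$. The long roots contribute equally to both sides. By \eqref{uj}, the nilradical of $\fq$ has $j+3$ roots $(u',-u_j)$ and $4-j$ roots $(u',u_j)$. The space $\fu/\fu\cap\fq$ has $4-j$ roots $(u',-u_j)$ and $3$ roots $(u',u_j)$. So the coefficient of $-u_j$ on the left side is $\frac12(2j-1)+(1-j)=\frac12$.
\end{proof}

\begin{proposition}\label{slice}
Let $A=f+f'+\fv^\perp$. Then $A\cap\overline\cO$ is a single $V$-orbit with trivial stabilizer, and it lies in $\cO$. It contains an $F$-rational point
\[
X=f+f'+X',\qquad [h,X']=6X',\quad[h',X']=-8X'.
\]
\end{proposition}

\begin{proof}
Let $\mathrm{pr}:\g\to\fh$ be the orthogonal projection, which is $U$-invariant on $f+\fu^\perp$. Put
\[
\Sigma=\{X\in f+\g^e:\ \mathrm{pr}(X)\in f'+\fh^{e'}\}.
\]
The action maps $U\times(f+\g^e)\to f+\fu^\perp$ and $N\times(f'+\fh^{e'})\to f'+(\fn^\perp\cap\fh)$ are isomorphisms \cite[Lemma 2.1]{GG}. Hence $V\times\Sigma\to A$ is an isomorphism over $F$.

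By Lemma \ref{Q}, $f+f'$ is orthogonal to $\fq\cap\fv=\fq\cap\fu$. So $A\cap\fq^\perp$ has an $F$-point, and therefore $\Sigma\cap\overline\cO$ has one. It remains to show, over $\overline F$, that $\Sigma\cap\overline\cO$ is a single point of $\cO$ of the stated form.

\emph{Finiteness.} Let $\cO'\subset\overline\cO$ be an orbit which meets $A$. At a point $X\in A$ we have $\fv\cap\g^X=0$, so the restriction map $\cO'\to\fv^*$ is a submersion at $X$. Thus $\cO'\cap A$ has dimension $\dim\cO'-108$. The group $V$, of dimension $108$, acts freely on it. It follows that $\cO'=\cO$ and that $\Sigma\cap\overline\cO$ is finite.

\emph{Shape of the points.} The action $z\mapsto z^2\Ad((h+h')(z))$ of $\mathbb G_m$ preserves this finite set, so it fixes each point. By \eqref{dec}, each point is $f+f'+v_6\otimes x$, where $x\in J$ has $h'$-weight $-8$. The centralizer $Z_H(f')$ therefore permutes the finite set as well. It is connected, so it fixes $x$. As $J=S_{17}\oplus S_9$, the element $x$ lies on the lowest weight line of $S_9$. If only $x=0$ occurs, we are done. Otherwise this line is spanned by a $Z_H(f')$-fixed vector $x_0$, and we must show that $X_c=f+f'+c\,v_6\otimes x_0$ lies in $\overline\cO$ for at most one $c$.

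\emph{Passage to a smaller nilpotent element.} The nilpotent cone $\mathcal N$ of $\fh$ is normal, and its regular orbit has a complement of codimension two \cite{Ko}. So $\Ad(g)f'\mapsto gx_0$ extends to an $H$-equivariant morphism $\kappa:\mathcal N\to J$, homogeneous of degree $4$. If $X_c\in\overline\cO$, then by continuity
\begin{equation}\label{fam}
f+y+c\,v_6\otimes\kappa(y)\in\overline\cO\qquad\text{for all }y\in\mathcal N .
\end{equation}

The roots with integral coordinates define a subalgebra $\so_{16}\subset\g$, and $\g=\so_{16}\oplus\Delta$ with $\Delta$ a half-spin module. Under $(e,h,f)$, the standard module of $\so_{16}$ is $S_7\oplus V_9$, with $V_9$ trivial of dimension $9$. Thus $\Spin(V_9)\subset H$, and $J$ restricts to the sum of a trivial line, $V_9$ and the spin module.

Take $y$ regular nilpotent in $\so(V_9)$, with a weight basis $w_8,\dots,w_{-8}$ such that $yw_j=w_{j-2}$. The vector $\kappa(y)$ is fixed by the center of $\Spin(V_9)$, and it has weight $-8$ for the neutral element of $y$. So it is a multiple of $w_{-8}$. The element \eqref{fam} is therefore
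\[
Y_b=f+y+b\,v_6\wedge w_{-8}\in\so_{16},\qquad b=c\kappa_0,
\]
with $\kappa_0$ independent of $c$. Centralizers of elements of $\overline\cO$ have dimension at least $32$. It suffices to show that $\dim\g^{Y_b}\ge32$ for only one $b$, and that this $b$ is non-zero.

\emph{Jordan types.} The operator $Y_b$ lowers weights by $2$ on $S_7\oplus V_9$. It differs from $f+y$ only in that $Y_bw_8=w_6+bb_1v_6$ and $Y_bv_{-6}=-bb_2w_{-8}$, for certain constants $b_1,b_2\ne0$. Hence $Y_b^8w_8=(1-b^2b_1b_2)w_{-8}$. The Jordan type is $(9,7)$ if this is non-zero. For the two remaining values $b=\pm b_0\neq0$, we have $Y_b^8=0$ and $Y_b^7$ has rank two, so the type is $(8,8)$. These two elements are exchanged by $(-1_{S_7},1_{V_9})$, which has determinant $-1$. So they lie in the two different very even orbits.

The dimension of a centralizer is the number of irreducible summands of $\g$ under the associated $\mathrm{SL}_2$. For type $(9,7)$,
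\[
\so_{16}=\wedge^2S_7\oplus\wedge^2S_9\oplus(S_7\otimes S_9),\qquad \Delta=(S_7\oplus S_1)\otimes(S_{11}\oplus S_5),
\]
which gives $14+14=28$. For type $(8,8)$, the module $\so_{16}=\wedge^2(S_8\oplus S_8)$ has $16$ summands. The module $\Delta$ is $\wedge^{\rm even}S_8$ for one orbit and $\wedge^{\rm odd}S_8$ for the other. These have $1+4+8+4+1$ and $1+6+6+1$ summands, so the totals are $34$ and $30$. Exactly one $b$ qualifies, and it is non-zero.
\end{proof}

\section{Twisted Jacquet modules}

Fix a finite place $v$; in this section groups stand for their $F_v$-points. For a smooth representation $\Omega$ of $G$, let $\cJ(\Omega)$ be its space of $(U,\psi_f)$-coinvariants, a representation of $H$. For representations of $H$, let $\Wh$ denote the $(N,\psi_{f'})$-coinvariants. Both functors are exact.

\begin{proposition}\label{jac}
For every $t\in T_H(\C)$, the representation $I_H(t)$ is a subquotient of $\cJ(I_G(t))$, and $\dim\Wh\cJ(I_G(t))=1$.
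\end{proposition}

\begin{proof}
The $HU$-orbit of the base point of $Q\backslash G$ is locally closed. So the restriction of $I_G(t)$ to $HU$ has as a subquotient the unnormalized compact induction of $\chi_t\delta_Q^{1/2}$ from $B^-(Q\cap U)$. For $\phi$ in this space, consider
\[
g\longmapsto\int_{(Q\cap U)\backslash U}\phi(ug)\psi_f(u)^{-1}\,du,\qquad g\in H .
\]
By Lemma \ref{Q}, this is well defined and belongs to $I_H(t)$. The map is integration along the fibers over $B^-\backslash H$, so it is onto. It factors through the $(U,\psi_f)$-coinvariants. This proves the first assertion, and shows that the dimension is at least $1$.

For the upper bound, view $Q\backslash G$ as the set of conjugates $Q_1$ of $Q$. The $V$-orbit of $Q_1$ carries a non-zero $(V,\psi_{f+f'})$-equivariant functional only if $f+f'$ is orthogonal to $\fq_1\cap\fv$, and then the functional is unique up to a scalar. In that case $A\cap\fq_1^\perp$ has an $F_v$-point. By Proposition \ref{slice}, this point is $V(F_v)$-conjugate to $X$. It lies in $\cO$, so it determines $Q_1$. Hence only one orbit carries such a functional. The action is algebraic, so the bound follows from \cite[\S6]{BZ}.
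\end{proof}

\begin{corollary}\label{sub}
Let $t$ be small, and let $\Omega$ be a subquotient of $I_G(t)$ with $\Wh\cJ(\Omega)\ne0$.
\begin{enumerate}
\item $\Wh\cJ(\Omega)$ is a line, and every irreducible generic subquotient of $\cJ(\Omega)$ is isomorphic to $I_H(t)$.
\item $\cJ(\Omega)$ contains $I_H(t)$ as a subrepresentation.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition \ref{jac} and exactness, $\Wh\cJ(\Omega)$ is a line on which the Bernstein center \cite{Be} of $H$ acts as it does on $I_H(t)$. Since $I_H(t)$ is irreducible, it is the only irreducible representation with this character of the center. This proves (1).

Let $\mathfrak z$ be the center of the block of $I_H(t)$, and let $\fm\subset\mathfrak z$ be the annihilator of $I_H(t)$. If a representation in this block is killed by $\fm$, then all its irreducible subquotients are $I_H(t)$. So its length is the dimension of its Whittaker coinvariants.

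Choose a finitely generated subrepresentation $J_1\subset\cJ(\Omega)$ in this block with $\Wh J_1\ne0$. As $\fm$ kills $\Wh J_1$, we have $\Wh(\fm J_1)=0$, and hence $\fm J_1/\fm^2J_1=0$. The Iwahori-fixed vectors of $\fm J_1$ generate it and form a finitely generated $\mathfrak z$-module. By Nakayama's lemma, some $z\in1+\fm$ kills $\fm J_1$. Then $zJ_1$ is killed by $\fm$, and $\Wh(zJ_1)=\Wh J_1$. So $zJ_1\simeq I_H(t)$.
\end{proof}

\section{Non-vanishing of the Whittaker coefficient}

\begin{proposition}\label{nonv}
The functional $\cF_{\fv,f+f'}$ does not vanish on $R$.
\end{proposition}

\begin{proof}
Suppose that it vanishes. Let $X=f+f'+X'$ be as in Proposition \ref{slice}. We apply Lemma \ref{exch}(1) along two deformations.

First take $d=h$, $Z=h'$, $\fn_0=\fn$ and $0<\lambda\le1$. The elements $f,f',X'$ have $(h,h')$-weights $(-2,0)$, $(0,-2)$, $(6,-8)$. So their $d_\lambda$-weights are $-2$, $-2\lambda$, $6-8\lambda$.

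We check (E1). These three weights are $\ge-2$, so $X$ is orthogonal to all vectors of $d_\lambda$-weight $>2$. It is also orthogonal to $[\fn,\fn]$. It remains to treat $[n,x]$, where $n\in\fn$ has weight $(0,j)$ with $j\ge2$, and $x$ is a weight vector of $d_\lambda$-weight $\ge1$. This bracket is orthogonal to $f$, because $[f,n]=0$. It can pair with $f'$ or $X'$ only if $x$ has weight $(0,2-j)$ or $(-6,8-j)$. In both cases the $d_\lambda$-weight of $x$ would be $\le0$. So (E1) holds.

We check (E2). We have $E_1=0$, since $h+h'$ has even weights. For $\lambda<1$ only $f$ contributes to $\omega$. So $\omega$ is $Z$-invariant, with radical $E_\lambda\cap\g^f$. The $h$-weights are $\le0$ on $\g^f$ and $>1$ on $E_\lambda^-$, which gives (E2).

For small $\lambda$ we have $\fv_\lambda=\fv$ and $\psi_X=\psi_{f+f'}$ on $V$. Hence $\cF_{\fv_1,X}$ vanishes on $R$, where $\fv_1$ is the sum of the positive weight spaces of $h+h'$.

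For the second deformation take $d=h+h'$ and $\fn_0=0$. Since $[d,X]=-2X$, there is an $F$-rational triple $(e_X,h_X,X)$ with $[d,h_X]=0$. The cocharacter $Z_1=d-h_X$ centralizes this triple. From \eqref{dec} we find $\dim\g^d=4+2+14=20$, whereas $\dim\g^{h_X}=32$. So $Z_1\ne0$. The centralizer of the triple is thus an isotropic group of type $G_2$, and hence it is split.

Let $T_X$ be a split maximal torus of this centralizer containing $Z_1$. Then $M_X=Z_G(T_X)$ is a Levi subgroup of type $E_6$ in whose Lie algebra $X$ is regular. Choose $Z\in X_*(T_X)$ with centralizer $M_X$, such that $Z$ is positive on every weight space of $T_X$ on which $Z_1$ is positive.

For $\lambda\ge0$ the element $X$ has $d_\lambda$-weight $-2$, so (E1) holds. The form $\omega$ is $Z$-invariant, with radical $E_\lambda\cap\g^X$. On $E^-_\lambda$ the $Z_1$-weights are $\le0$, so the $h_X$-weights are $>1$. This gives (E2). Therefore $\cF_\lambda$ vanishes on $R$ for large $\lambda$.

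For such $\lambda$, the functional $\cF_\lambda$ is the constant term along a parabolic $F$-subgroup with Levi subgroup $M_X$, followed by a Whittaker coefficient on $M_X$. This parabolic subgroup is $G(F)$-conjugate to $\overline P$, since the diagram $E_8$ has only one subdiagram $E_6$. All Whittaker data of $M$ are $M(F)$-conjugate, since its center is a split torus. This contradicts Proposition \ref{res}(3).
\end{proof}

\section{Cuspidality}

Fix one place $v\notin S$, and write $R=R_v\otimes R^v$. By Propositions \ref{res}(1) and \ref{nonv}, Corollary \ref{sub} applies to $R_v$. Let $R_v^\flat\subset R_v$ be the preimage of the subrepresentation $I_H(t_v)\subset\cJ(R_v)$. The space $R^\flat=R_v^\flat\otimes R^v$ is stable under $H(\A)$.

\begin{proposition}\label{cusp}
The function $\Phi_\varphi$ is cuspidal for every $\varphi\in R^\flat$.
\end{proposition}

\begin{proof}
Let $Z\in\Lambda$ be a fundamental coweight of $H$, identified with $(0,Z)\in X_*(T)$. Let $N_Z$ be the unipotent radical of the corresponding maximal parabolic subgroup of $H$. We use Lemma \ref{exch} with $d=h$, $\fn_0=\fn_Z$, $X=f$ and $\lambda>0$. Conditions (E1) and (E2) hold as in Section 6, and $f\perp E_\lambda$. For small $\lambda$ we have $V_\lambda=N_ZU$, so we must show that $\cF_\lambda$ then vanishes on $R^\flat$. For large $\lambda$, the functional $\cF_\lambda$ factors through the constant term along $P_Z$.

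By \eqref{dec} we may take $Y_\lambda=E_\lambda\cap(v_{-6}\otimes J)$, which is an abelian subalgebra. A vector of $J$ of $Z$-weight $j$ occurs here exactly when $\lambda j=7$. Hence
\begin{equation}\label{sum}
\sum_{\lambda>0}\tr(Z|Y_\lambda)=2\rho_s\cdot Z .
\end{equation}

Let $a=Z(\varpi)\in T_H(F_v)$. It acts on the space $\mathcal M_\lambda$ of $(V_\lambda(F_v),\psi_f)$-coinvariants of $R_v$. For $\lambda$ with $E_\lambda=0$, put
\[
m_\lambda=n(Z)-\tfrac12\tr(Z|\fv_\lambda)-\tfrac12\sum_{\lambda'>\lambda}\tr(Z|Y_{\lambda'}).
\]
Call $r\in R_v$ \emph{$\lambda$-bounded} if its image in $\mathcal M_\lambda$ lies in a finite-dimensional $a$-stable subspace on which all eigenvalues of $a$ have absolute value $<q^{m_\lambda}$. We claim that
\begin{equation}\label{claim}
\cF_\lambda(r\otimes r')=0\quad\text{for all $\lambda$-bounded $r$ and all $r'\in R^v$.}
\end{equation}

For large $\lambda$, Proposition \ref{res}(2) shows that $r\mapsto\cF_\lambda(r\otimes r')$ is an eigenfunctional of $a$ with eigenvalue $q^{m_\lambda}$. So \eqref{claim} holds. Now let $E_\lambda\ne0$, assume \eqref{claim} for $\lambda+$, and let $r$ be $(\lambda-)$-bounded.

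The group $Y_\lambda(F_v)$ acts smoothly on $\mathcal M_{\lambda-}$. A finite-dimensional $a$-stable subspace is fixed by an open subgroup, and hence by all its conjugates under powers of $a$. These conjugates exhaust $Y_\lambda(F_v)$. So the function $y\mapsto\cF_{\lambda-}(y(r\otimes r'))$ on $[Y_\lambda]$ is $Y_\lambda(F_v)$-invariant. It is constant, because $F+F_v$ is dense in $\A$. Lemma \ref{exch}(2) gives
\begin{equation}\label{step}
\cF_{\lambda-}(r\otimes r')=\int_{E^-_\lambda(\A)}\cF_{\lambda+}(x(r\otimes r'))\,dx .
\end{equation}

The image of $xr$ in $\mathcal M_{\lambda+}$ is a compactly supported function of $x\in E_\lambda^-(F_v)$. Indeed, $r$ is fixed by all small $y\in E^+_\lambda(F_v)$, so this image vanishes unless $\psi(\omega(x,y))=1$ for all such $y$. Integration over $x$ therefore defines a map $\theta:\mathcal M_{\lambda-}\to\mathcal M_{\lambda+}$, and
\[
a\circ\theta=q^{\tr(Z|E_\lambda^-)}\,\theta\circ a .
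\]
By the duality given by $\omega$,
\[
\tr(Z|\fv_{\lambda+})-\tr(Z|\fv_{\lambda-})=\tr(Z|Y_\lambda)-2\tr(Z|E^-_\lambda).
\]
Thus $m_{\lambda+}=m_{\lambda-}+\tr(Z|E_\lambda^-)$, and any representative $r_1\in R_v$ of $\theta(r)$ is $(\lambda+)$-bounded. The right side of \eqref{step} is the integral of $\cF_{\lambda+}(r_1\otimes xr')$ over the components of $x$ away from $v$. It vanishes by assumption. This proves \eqref{claim} by descending induction.

It remains to show that every $r\in R_v^\flat$ is $\lambda$-bounded for small $\lambda$. The map $(x,y)\mapsto(y,x)$ is an automorphism of the root system $E_8$, so it lies in $W$. Hence $n(Z)\ge\rho\cdot Z$. Since $\tr(Z|\fu)=0$, formula \eqref{sum} gives
\[
m_\lambda\ge-\tfrac12\tr(Z|\fn_Z)+(\rho-\rho_s)\cdot Z .
\]
The image of $r$ in $\mathcal M_\lambda$ lies in the Jacquet module $I_H(t_v)_{N_Z}$. There $a$ acts locally finitely, with the eigenvalues $q^{-\tr(Z|\fn_Z)/2}\chi_{t_v}((wZ)(\varpi))$ for $w$ in the Weyl group of $H$. The four fundamental coweights are sums of coroots as follows.
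\[
\begin{array}{l|c|c}
Z&\text{number of coroots}&(\rho-\rho_s)\cdot Z\\ \hline
(1,1,0,0)&1&2\\
(2,1,1,0)=(1,1,0,0)+(1,0,1,0)&2&3\\
(3,1,1,1)=(2,0,0,0)+(1,1,1,1)&2&3\\
(2,0,0,0)&1&1
\end{array}
\]
Since $t_v$ is small, $|\chi_{t_v}((wZ)(\varpi))|<q^{(\rho-\rho_s)\cdot Z}$ in each case. So $r$ is $\lambda$-bounded.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{orth}}
At the place $v$ of Section 7, the functional $\cF_{\fv,f+f'}$ factors through the line $\Wh\cJ(R_v)=\Wh I_H(t_v)$, and $R_v^\flat$ maps onto this line. By Proposition \ref{nonv}, there is thus $\varphi\in R^\flat$ such that $\Phi_\varphi$ has a non-zero Whittaker coefficient.

The descents of elements of $R^\flat$ have uniform moderate growth, and they are cuspidal by Proposition \ref{cusp}. So they and all their derivatives decrease rapidly \cite[I.2]{MW}. Decompose $L^2_{\rm cusp}([H])$ into irreducible subspaces. By Sobolev's lemma, the corresponding expansion of $\Phi_\varphi$ converges locally uniformly. Hence the projection of $\Phi_\varphi$ to some irreducible $\sigma$ has a non-zero Whittaker coefficient. This $\sigma$ is cuspidal and globally generic.

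Let $v'\notin S$. Descent followed by projection is a non-zero $H(\A)$-map $R^\flat\to\sigma$. At $v'$ it factors through $\cJ(R_{v'})$, or through its subrepresentation $I_H(t_v)$ if $v'=v$. So $\sigma_{v'}$ is an irreducible generic subquotient of $\cJ(R_{v'})$. By Corollary \ref{sub}(1), $\sigma_{v'}\simeq I_H(t_{v'})$, which is unramified with Satake parameter $t_{v'}$. \qed

\subsection{Proof of Theorem \ref{main}}\label{last}
We use two known consequences of the theta correspondence between symplectic groups and split even orthogonal groups.
\begin{itemize}
\item[(T1)] Let $\pi$ be a globally generic cuspidal representation of $\PGSp_8(\A)$. Then either $\pi$ is a weak lift of a globally generic cuspidal representation of $\PGSO_8(\A)$, or $\pi$ has a weak lift to a globally generic cuspidal representation of $\PGSO_{10}(\A)$.
\item[(T2)] Let $\tau$ be a globally generic cuspidal representation of $\PGSO_8(\A)$ such that $L^S(s,\tau,\std)$ has a pole at $s=1$. Then $\tau$ is a weak lift of a cuspidal representation of $\PGSp_6(\A)$.
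\end{itemize}
The lifts are taken along $\Spin_7\subset\Spin_8\subset\Spin_9\subset\Spin_{10}$. In (T1) one takes the first non-zero theta lift of $\pi$. The required non-vanishing, cuspidality and genericity are proved in \cite{GRS1}. They can be tested on the isometry groups, so they hold for similitude lifts as well. For the Satake parameters see \cite{Ra}, and for similitude groups \cite{CG} and the appendix of \cite{GT}.

Let $\pi$ be as in Conjecture \ref{conj}. Suppose first that $\pi$ lifts to a globally generic cuspidal $\tau$ on $\PGSO_{10}(\A)$. Then $L^S(s,\tau,\std)=\zeta^S(s)L^S(s,\pi,\std)$ for large $S$. This has a pole at $s=1$, by (A1) for $\pi$. Theorem \ref{orth}(2) gives a cuspidal and globally generic weak lift of $\pi$.

Otherwise $\pi$ is a weak lift of a globally generic cuspidal $\tau$ on $\PGSO_8(\A)$, and
\[
L^S(s,\pi,\std)=\zeta^S(s)L^S(s,\tau,r_1),\qquad L^S(s,\pi,\mathrm{spin})=L^S(s,\tau,r_2)L^S(s,\tau,r_3).
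\]
By (A1), the first function has at most a simple pole at $s=1$, so $L^S(s,\tau,r_1)$ is holomorphic there. No $L^S(s,\tau,r_i)$ vanishes at $s=1$. So if the spin $L$-function is holomorphic at $s=1$, then Theorem \ref{orth}(1) applies. It gives a cuspidal and globally generic weak lift of $\pi$. (By (A2), the behavior of these $L$-functions at $s=1$ does not depend on the choice of $S$.)

In the remaining case, $L^S(s,\tau,r_2)$ or $L^S(s,\tau,r_3)$ has a pole at $s=1$. Twisting $\tau$ by triality does not change the images of its Satake parameters in $F_4(\C)$. By (T2), these images come from a cuspidal representation $\pi_0$ of $\PGSp_6(\A)$. Here $\Spin_7(\C)$ may be taken to be the derived group of the Levi subgroup of $F_4(\C)$ whose roots are orthogonal to $\varepsilon_4$, since the two copies of $\Spin_7(\C)$ have the same maximal torus. View $\pi_0$ as a representation of the dual Levi subgroup of $H$, which has type $C_3$. A constituent of the induced representation which is unramified almost everywhere is automorphic \cite{La}, and it is a weak lift of $\pi$. \qed

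\begin{thebibliography}{CKPSS}
\bibitem[Be]{Be} J. Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[Ca]{Ca} R. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[CG]{CG} G. Chenevier and W. T. Gan, \emph{Triality and functoriality}, arXiv:2510.21169.
\bibitem[CKPSS]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).
\bibitem[FJLS]{FJLS} B. Fu, D. Juteau, P. Levy and E. Sommers, \emph{Generic singularities of nilpotent orbit closures}, Adv. Math. 305 (2017).
\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
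\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{Theta correspondences for $\mathrm{GSp}(4)$}, Represent. Theory 15 (2011).
\bibitem[Gi]{Gi} D. Ginzburg, \emph{On certain global constructions of automorphic forms related to small representations of $F_4$}, arXiv:1503.06409.
\bibitem[GH]{GH} D. Ginzburg and J. Hundley, \emph{Constructions of global integrals in the exceptional groups}, arXiv:1108.1401.
\bibitem[GRS1]{GRS1} D. Ginzburg, S. Rallis and D. Soudry, \emph{Periods, poles of $L$-functions and symplectic-orthogonal theta lifts}, J. reine angew. Math. 487 (1997), 85--114.
\bibitem[GRS2]{GRS2} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\mathrm{GL}(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GGS]{GGS} R. Gomez, D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).
\bibitem[HL]{HL} J. Hundley and B. Liu, \emph{On automorphic descent from $\mathrm{GL}_7$ to $G_2$}, J. Eur. Math. Soc. 25 (2023).
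\bibitem[Ka]{Ka} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo Sect. IA 28 (1982).
\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem[La]{La} R. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1, 1979.
\bibitem[Lap]{Lap} E. Lapid, \emph{A remark on Eisenstein series}, in: Eisenstein series and applications, Progr. Math. 258, 2008.
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Ra]{Ra} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. 104 (1982).
\bibitem[Sh1]{Sh1} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, Amer. Math. Soc. Colloq. Publ. 58, 2010.
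\bibitem[Sh2]{Sh2} F. Shahidi, \emph{Arthur packets and the Ramanujan conjecture}, Kyoto J. Math. 51 (2011).
\bibitem[TT]{TT} \emph{Twisted endoscopy and triality}, preprint, arXiv:2612.41383.
\end{thebibliography}

\end{document}
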